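\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem \ref{thm:rational}}
\newtheorem*{thmB}{Theorem \ref{thm:main}}
\newtheorem*{thmC}{Theorem \ref{thm:linear}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Eu}{\mathrm{Eu}}

\title{Symmetric Verra fourfolds and birational involutions of $\PP^4$}
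\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth symmetric Verra fourfold is rational, and that a very general one is determined up to isomorphism by the conjugacy class of its involution in the Cremona group of $\PP^4$. We also construct smooth members whose involution is linearizable, so that linearizability of involutions on rational fourfolds is not deformation invariant.
\end{abstract}

\maketitle

\section{Introduction}

The theory of atoms of Katzarkov--Kontsevich--Pantev--Yu~\cite{KKPY} extracts birational invariants from Iritani's blowup formula~\cite{Iri}. In dimension four it has an integral refinement, found in~\cite{OAI} and recast in terms of atoms by Gu\'er\'e~\cite{Gue2}, who deduced that a very general Verra fourfold is irrational.

A Verra fourfold $X$ is a double cover $w^2=f(x,y)$ of $\PP^2\times\PP^2$, where $f$ has bidegree $(2,2)$. It is \emph{symmetric} if $f(x,y)=f(y,x)$, and it then carries the involution
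\[
\epsilon(x,y,w)=(y,x,w).
\]
Following Fay~\cite{Fay}, we call $X$ \emph{$\ZZ/2$-Hodge-general} if every $\epsilon$-invariant rational Hodge class comes from $\PP^2\times\PP^2$. Using the equivariant atoms of Cavenaghi--Katzarkov--Kontsevich~\cite{CKK}, Fay showed that such a pair $(X,\epsilon)$ is not linearizable in the sense below. She also showed that a very general member of the $12$-dimensional symmetric family is $\ZZ/2$-Hodge-general.

\begin{definition}
A variety with an involution is \emph{linearizable}, or \emph{$\ZZ/2$-rational}, if it is equivariantly birational to a projective space with a linear involution.
\end{definition}

Her theorem leaves three questions. Does the obstruction come from the variety or from the involution? Which of these pairs are equivariantly birational to each other? Is the generality hypothesis needed? Our first result shows that the obstruction comes entirely from the involution.

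\begin{thmA}
Let $X$ be a smooth symmetric Verra fourfold. Then $X$ and $X/\epsilon$ are rational.
\end{thmA}

Each $X$ therefore defines a conjugacy class of involutions in $\Cr_4=\operatorname{Bir}(\PP^4)$. In $\Cr_2$, an involution is determined up to conjugacy by its fixed curve of positive genus, and is linearizable if there is none~\cite{BB}. In $\Cr_3$, involutions have been studied through non-uniruled fixed surfaces~\cite{Pro} and through intermediate Jacobians~\cite{CTT}. Here the fixed locus is a rational surface, the quotient is rational, and there is no odd cohomology. Nevertheless the conjugacy class remembers the fourfold.

\begin{thmB}
Let $X$ and $X'$ be smooth symmetric Verra fourfolds, and assume that $X$ is $\ZZ/2$-Hodge-general. Their involutions are conjugate in $\Cr_4$ if and only if $(X,\epsilon)$ and $(X',\epsilon')$ are isomorphic.
\end{thmB}

Thus the moduli space, minus countably many proper subvarieties, injects into the set of conjugacy classes of involutions in $\Cr_4$. In particular, the plane quartic $f(x,x)=0$ is an invariant of the conjugacy class. Finally, the generality hypothesis in Fay's theorem cannot be removed.

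\begin{thmC}
There are smooth symmetric Verra fourfolds $X$ for which $(X,\epsilon)$ is linearizable. Hence linearizability is not constant in connected smooth projective families of rational fourfolds with an involution.
\end{thmC}

Rationality itself is not deformation invariant in dimension four, by Hassett--Pirutka--Tschinkel~\cite{HPT}. In our family all fibres are rational, and it is the involution that changes type.

Theorem~\ref{thm:rational} comes from a duality which makes $X$ birational to the quotient of another symmetric Verra fourfold. For Theorem~\ref{thm:main} we combine Fay's bound for surface centres with the integral refinement of~\cite{OAI,Gue2}. This shows that the transcendental lattice of $X$ is an equivariant birational invariant. We then recover $X$ from that lattice, using results of Laszlo~\cite{Las} and van Geemen~\cite{vG}. The closest Torelli theorem is that of Jacovskis--Meinsma--Moschetti~\cite{JMM}. It treats Verra fourfolds with no primitive Hodge classes, whereas a symmetric one has at least seven.

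\begin{remark}
We do not determine the whole locus of linearizable members. Nor do we decide whether a very general $(X,\epsilon)$ is stably linearizable, since the invariant used here is specific to dimension four.
\end{remark}

\section{Integral equivariant Hodge invariants}
\label{sec:invariants}

We work over $\CC$ unless another field is specified. Let $Y$ be a smooth projective variety, possibly disconnected, with an action of a finite group $G$ that is transitive on its components. Let $\HH^G(Y)\subset H^*(Y,\QQ)$ be the space of $G$-invariant Hodge classes. Choose a homogeneous basis $\alpha_0=1,\alpha_1,\dots,\alpha_m$ of it, and put $\tau=\sum t^i\alpha_i$.

We identify two Novikov monomials $Q^d$ and $Q^{d'}$ when $d$ and $d'$ have the same degree on every $G$-invariant divisor class. Let $R_Y$ be the graded completed $\CC$-algebra in these monomials and the $t^i$, as in~\cite[Section~2.2]{Iri}. It is a domain. Let $K_Y$ be an algebraic closure of its fraction field, and set
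\[
\kappa^Y_\tau=\Eu_\tau\star_\tau(-),\qquad
\Eu_\tau=c_1(Y)+\sum_i\Bigl(1-\frac{\deg\alpha_i}{2}\Bigr)t^i\alpha_i .
\]
This operator commutes with $G$. It preserves parity, the span of the Hodge classes, and the orthogonal complement of that span; see~\cite[Lemma~5.1]{Fay} and~\cite[Section~1]{Gue2}.

\begin{definition}[Invariant Hodge rank]
For $\lambda\in K_Y$, let $\rho^G_Y(\lambda)$ be the multiplicity of $\lambda$ in the characteristic polynomial of $\kappa^Y_\tau$ on $\HH^G(Y)\otimes K_Y$.
\end{definition}

This is the rank $\rho^G$ of~\cite{Fay}, taken at the generic invariant parameter.

Suppose that $Y$ is a surface, or a fourfold with $h^{2,0}=0$. Let $T(Y)$ be the orthogonal complement of the Hodge classes in the middle integral cohomology modulo torsion. Then $H^{\mathrm{even}}(Y,\QQ)$ is the direct sum of $T(Y)_\QQ$ and the Hodge classes, so $\kappa^Y_\tau$ acts on $T(Y)\otimes R_Y$.

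\begin{lemma}[Constancy]\label{lem:constant}
Let $Y$ be a fourfold with $h^{2,0}=0$. Consider the generalized eigenspaces of $\kappa^Y_\tau$ in $T(Y)\otimes K_Y$ whose eigenvalues satisfy $\rho_Y^G(\lambda)\le2$. Their sum has the form $M(Y)\otimes_\CC K_Y$ for a subspace $M(Y)\subset T(Y)_\CC$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the restriction of $\kappa^Y_\tau$ to $T(Y)$, and let $P$ be the spectral projector onto the sum in question. The condition on $\lambda$ is Galois invariant. Hence $P$ is a polynomial in $\kappa$ over the fraction field of $R_Y$.

A second derivative of the Gromov--Witten potential along two classes of $T(Y)\subset H^4(Y)$ has weight one for the Euler field. It therefore equals its own derivative along $\Eu_\tau$, which is the corresponding matrix coefficient of $\kappa$. It follows that
\[
\partial\kappa/\partial t^i=\alpha_i\star_\tau(-)\qquad\text{on }T(Y).
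\]
By the divisor equation, the derivation $Q^d\mapsto(\xi\cdot d)Q^d$ sends $\kappa$ to $\xi\star_\tau(-)$, for each invariant divisor class $\xi$.

Let $\partial$ be any of these derivations. Then $\partial\kappa$ commutes with $\kappa$, and so with $P$. Differentiating $[P,\kappa]=0$ gives $[\partial P,\kappa]=0$, whence $[\partial P,P]=0$. Differentiating $P^2=P$ now gives $(2P-1)\partial P=0$, so $\partial P=0$. A fraction killed by all these derivations is constant, as one sees by comparing the leading monomials of its numerator and denominator. Thus $P$ has entries in $\CC$.
\end{proof}

\begin{definition}
For $Y$ as in Lemma~\ref{lem:constant}, put $T_G(Y)=T(Y)\cap M(Y)$. This is a primitive sublattice of $T(Y)$.
\end{definition}

In Section~\ref{sec:obstruction} we show that $T_G(Y)$ is a $G$-birational invariant.

\section{Rationality of symmetric Verra fourfolds}

Let $W$ be a three-dimensional vector space over an algebraically closed field $k$ of characteristic zero. A quadratic form $b$ on $\Sym^2W$ defines a symmetric $(2,2)$-form
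\[
f(x,y)=b(xy),\qquad x,y\in W.
\]
The products $xy$ fill out an irreducible cubic hypersurface, so the map $b\mapsto f$ is injective. Both spaces have dimension $21$, so it is bijective. Write $X_b$ for the double cover $w^2=b(xy)$ of $\PP(W)\times\PP(W)$, and $p_1,p_2$ for its two projections to $\PP(W)$.

\subsection{The quotient}
Let $Y_b\to\operatorname{Gr}(2,W)$ be the quadric surface bundle whose fibre over $\ell\subset W$ is
\[
\{w^2=b(u)\}\subset\PP(\Sym^2\ell\oplus k).
\]
The map $(x,y,w)\mapsto(\langle x,y\rangle,xy,w)$ has the $\epsilon$-orbits as its general fibres. It identifies $X_b/\epsilon$ birationally with $Y_b$.

\begin{lemma}\label{lem:bitangent}
For every $b$, the fibration $Y_b\to\operatorname{Gr}(2,W)$ has a rational section.
\end{lemma}

\begin{proof}
There is a two-dimensional subspace $\ell_0\subset W$ on which the quartic $b(x^2)$ is the square of a quadratic form $q$. For a smooth quartic, take a bitangent. The general case follows because the existence of such a subspace is a closed condition. For $\ell\ne\ell_0$, let $x$ span $\ell\cap\ell_0$. Then $(u,w)=(x^2,q(x))$ is a point of the fibre over $\ell$.
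\end{proof}

\subsection{Duality}
Identify $\Sym^2W^\vee$ with the dual of $\Sym^2W$ by $\langle\xi^2,xy\rangle=\xi(x)\xi(y)$. Identify $\PP(W)$ with $\operatorname{Gr}(2,W^\vee)$ by $x\mapsto x^\perp$. If $b$ is nondegenerate, let $b^\vee$ be the inverse form on $\Sym^2W^\vee$. The next statement is an elementary relative of the duality for Gushel--Mukai varieties~\cite{DK}.

\begin{proposition}[Duality]\label{prop:duality}
Assume that $b$ is nondegenerate and that the generic fibre of $p_1\colon X_b\to\PP(W)$ is smooth. Then this fibre is isomorphic to the generic fibre of $Y_{b^\vee}\to\PP(W)$. In particular, $X_b$ is birational to $X_{b^\vee}/\epsilon$.
\end{proposition}

\begin{proof}
Work over $k(\PP(W))$, and let $x$ be a vector representing the generic point. Let $b_1$ be the restriction of $b$ to $xW$; it is nondegenerate by hypothesis. Let $b_2$ be the restriction of $b^\vee$ to $\Sym^2(x^\perp)$, which is the annihilator of $xW$. The two generic fibres are $w^2=b_1$ and $w^2=b_2$.

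The isomorphism $\Sym^2W\to\Sym^2W^\vee$ defined by $b$ carries the orthogonal complement of $xW$ isometrically onto that annihilator. Hence $b\cong b_1\perp b_2$. Since $b$ is defined over $k$ and has rank six, it is hyperbolic, so we also have $b\cong b_1\perp(-b_1)$. Witt cancellation gives $b_2\cong-b_1$. Finally $-b_1\cong b_1$, because $-1$ is a square.
\end{proof}

\begin{theorem}[Rationality]\label{thm:rational}
Let $X$ be a smooth symmetric Verra fourfold. Then $p_1$ has a rational section, and both $X$ and $X/\epsilon$ are rational.
\end{theorem}

\begin{proof}
Write $X=X_b$. The generic fibre of $p_1$ is a smooth quadric. Choose a nondegenerate form $b_0$. Over the field of Puiseux series in $t$, the form $b+tb_0$ satisfies both hypotheses of Proposition~\ref{prop:duality}. By that proposition and Lemma~\ref{lem:bitangent}, the equation
\[
w^2=(b+tb_0)(xy)
\]
has a nonzero solution $(y,w)$. We may take its entries to be polynomials in the affine coordinates of $x$, with coefficients in some $\CC((t^{1/N}))$. Rescale it so that the least valuation of a coefficient is zero, and set $t=0$. This gives a rational section of $p_1$, so $X$ is rational.

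The quartic $b(x^2)=0$ is smooth~\cite[Proposition~A.1]{Fay}. Its restriction to a general $\ell$ is not a square, so $b$ has rank at least two on $\Sym^2\ell$. Thus the generic fibre of $Y_b$ is geometrically integral. The section of Lemma~\ref{lem:bitangent} has $w\neq0$, so it is a smooth point of that fibre. Projection from it shows that $Y_b$ is rational.
\end{proof}

\section{Linearizable symmetric Verra fourfolds}
\label{sec:linear}

Let $\mathcal F$ be the total space of $\mathcal O(1,1)$ over $\PP^2\times\PP^2$, with fibre coordinate $w$. Consider the following forms of bidegree $(1,1)$:
\begin{align*}
r&=x_1y_1+x_2y_2, & w'&=w-x_0y_0,\\
m&=x_2y_0+x_0y_2, & m'&=(x_1-x_2)y_0+x_0(y_1-y_2),\\
n&=x_1y_0-x_0y_1, & n'&=(x_1+x_2)y_0-x_0(y_1+y_2),\\
p&=x_1y_2+x_2y_1, & p'&=x_1y_1-x_2y_2 .
\end{align*}
The involution $\epsilon$ changes the signs of $n$ and $n'$ and fixes the other forms. Let $\mathcal L$ be the linear system on $\mathcal F$ spanned by the invariant forms
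\begin{equation}\label{eq:system}
\begin{gathered}
ww',\quad wm',\quad wp',\quad mw',\quad mm',\quad mp',\quad pw',\quad pm',\\
R=2wr-m^2+n^2,\qquad R'=4w'r+m'^2-n'^2 .
\end{gathered}
\end{equation}
Direct substitution shows that they all vanish on the three $\epsilon$-invariant surfaces
\begin{align*}
\Sigma_0&=\{x_0=y_0=w=0\},\\
\Sigma&=\{y=(x_0:x_1:-x_2),\ w=0\}=\{w=m=n=p=0\},\\
\Sigma'&=\{y=(x_0:x_2:x_1),\ w'=0\}=\{w'=m'=n'=p'=0\}.
\end{align*}

\begin{theorem}[Linearizable members]\label{thm:linear}
A general member $X$ of $\mathcal L$ is a smooth symmetric Verra fourfold, and $(X,\epsilon)$ is linearizable. Hence linearizability is not constant in the connected family of smooth symmetric Verra fourfolds.
\end{theorem}

\begin{proof}
Smoothness is Proposition~\ref{prop:smooth}. The coefficient of $ww'$ is nonzero, so $X$ has an equation $w^2+wg_1+g_2=0$, where $g_i$ is symmetric of bidegree $(i,i)$. Completing the square commutes with $\epsilon$. Thus $X$ is a symmetric Verra fourfold with its usual involution.

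The chart $x_0=y_0=1$ of $\mathcal F$ is an $\epsilon$-stable affine five-space. On it, $m,n,m',n'$ are independent linear forms in $x_1,x_2,y_1,y_2$, and $w-w'=1$. So $u=(w,m,n)$ and $u'=(w',m',n')$ together are homogeneous coordinates on its closure $\PP^5$.

Each form in~\eqref{eq:system} has degree at most three on this chart. The closure of $X$ is therefore an irreducible cubic in $\PP^5$. It contains the disjoint planes $u=0$ and $u'=0$, which are the closures of $\Sigma$ and $\Sigma'$. Its equation is
\[
F_{21}(u,u')+F_{12}(u,u')=0,
\]
with $F_{ij}$ of bidegree $(i,j)$. Neither term is zero, since otherwise $X$ would be singular along $\Sigma$ or $\Sigma'$. A general line joining the two planes thus meets the cubic in exactly one further point. Hence $(u,u')\colon X\dashrightarrow\PP^2\times\PP^2$ is birational, and
\[
\CC(X)=\CC(m/w,\ n/w,\ m'/w',\ n'/w').
\]
The involution acts on these generators with signs $+,-,+,-$, so it is linearizable. A very general symmetric Verra fourfold is not linearizable~\cite[Theorem~6.4]{Fay}, which gives the last assertion.
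\end{proof}

\section{Periods of symmetric Verra fourfolds}

Let $X$ be a smooth symmetric Verra fourfold, and let $G=\langle\epsilon\rangle$. Let $H_i$ be the pullback of the hyperplane class by $p_i$. By the Lefschetz theorem, $H^*(X,\ZZ)$ is torsion-free, it vanishes in odd degrees, and $H^2(X,\ZZ)=\ZZ H_1\oplus\ZZ H_2$. Put
\[
\Lambda=H^4(X,\ZZ),\qquad A=\langle H_1^2,H_1H_2,H_2^2\rangle,\qquad V=A^\perp\subset\Lambda .
\]
Here $H_1^2H_2^2=2$. Superscripts $\pm$ denote the eigenlattices of $\epsilon$. We use the following facts from~\cite[Section~3]{Fay}.
\begin{itemize}
\item The fixed locus $X^\epsilon$ is a double plane branched along a smooth quartic, so its total Betti number is $10$.
\item The lattices $\Lambda^+,\Lambda^-,V^+,V^-$ have ranks $16,8,14,7$.
\item The lattice $V^-$ consists of Hodge classes.
\end{itemize}
Thus $T(X)\subset V^+$, with equality exactly when $X$ is $\ZZ/2$-Hodge-general. By the Hodge--Riemann relations, $V^-$ is positive definite.

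\subsection{Lattices}
For a lattice $N$ we write $D(N)=N^\vee/N$. The \emph{degree} of a class in $\Lambda$ is the triple of its products with $H_1^2$, $H_1H_2$ and $H_2^2$. Adjunction gives
\[
c_1(X)=2(H_1+H_2),\qquad c_2(X)=2H_1^2+7H_1H_2+2H_2^2 .
\]
By Wu's formula, $\gamma^2\equiv\gamma\cdot H_1H_2\pmod 2$ for all $\gamma\in\Lambda$. In particular, $V$ is even.

\begin{lemma}\label{lem:E7}
The sublattice $A$ is primitive, $V^-\cong E_7(2)$, and $V^-=(1-\epsilon)V$.
\end{lemma}

The lattice $E_7(2)$ also appears in the related work of Camere--Garbagnati--Kapustka--Kapustka on symplectic involutions~\cite{CGKK}.

\begin{proof}
As a $\ZZ[G]$-module, $\Lambda$ is a sum of $a$ trivial modules, $a'$ sign modules and a free module. The ranks above give $a-a'=8$. Consider the spectral sequence
\[
\widehat H^p(G,H^q(X,\FF_2))\Longrightarrow\widehat H^{p+q}_G(X,\FF_2)=\widehat H^{p+q}_G(X^\epsilon,\FF_2).
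\]
The rows $q=2,6$ vanish because those modules are free. The rows $q=0,8$ split off, by restriction to a fixed point and pushforward from it. So the sequence degenerates, and $2+a+a'=10$. Hence $a'=0$, that is, $\Lambda^-=(1-\epsilon)\Lambda$.

For $\gamma\in\Lambda$ and $z\in\Lambda^-$ we have $(\gamma-\epsilon\gamma)\cdot z=2\gamma\cdot z$. Since $\Lambda$ is unimodular, the form $\langle z,z'\rangle=\frac12z\cdot z'$ on $\Lambda^-$ is integral and unimodular. The class $\delta=H_1^2-H_2^2$ has $\langle\delta,\delta\rangle=-2$, so it is primitive. Its orthogonal complement in $\Lambda^-$ is $V^-$.

The fixed locus has half the dimension of $X$. Arnold's lemma~\cite{Arn} therefore gives $\gamma\cdot\epsilon\gamma\equiv\gamma\cdot[X^\epsilon]\pmod2$, where $[X^\epsilon]=H_1^2+H_1H_2+H_2^2$. For $z=\gamma-\epsilon\gamma$ we obtain
\[
\langle z,z\rangle=\gamma^2-\gamma\cdot\epsilon\gamma\equiv\gamma\cdot\delta=\langle z,\delta\rangle\pmod 2 .
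\]
So $(V^-,\langle\,,\rangle)$ is even and positive definite, of rank $7$ and determinant $2$. It is therefore $E_7$.

The surfaces $\Sigma_0$ and $\Sigma$ of Section~\ref{sec:linear} have degrees $(0,1,0)$ and $(1,1,1)$. The smooth symmetric family is connected, so parallel transport gives classes $\sigma_0,\sigma\in\Lambda^+$ of these degrees on $X$. Take a class whose product with $\delta$ is $1$, and subtract multiples of $\sigma_0$ and $\sigma$. This gives $\gamma_0\in\Lambda$ of degree $(1,0,0)$. The degree map is thus onto $\ZZ^3$, and $A$ is primitive.

Finally, let $z\in V^-$ and write $z=\gamma-\epsilon\gamma$. Then $\gamma\cdot\delta=0$. Subtracting multiples of $\sigma_0$ and $\sigma$ moves $\gamma$ into $V$ without changing $z$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $X'$ be a second smooth symmetric Verra fourfold. Every Hodge isometry $V^+(X)\to V^+(X')$ extends to a Hodge isometry $V(X)\to V(X')$.
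\end{lemma}

\begin{proof}
The gluing group $V/(V^+\oplus V^-)$ embeds in both $D(V^+)$ and $D(V^-)$. By Lemma~\ref{lem:E7}, its image in $D(V^-)$ is $\frac12V^-/V^-\cong E_7/2E_7$, with quadratic form $\frac12\langle z,z\rangle\bmod 2$. Let $\Gamma$ be its image in $D(V^+)$. We claim that
\begin{equation}\label{eq:glue}
\Gamma=\{\alpha\in D(V^+)[2] : \alpha^2\in\ZZ\}.
\end{equation}
The inclusion $\subset$ is clear, and $|\Gamma|=2^7$. Since $|D(V)|=|D(A)|=2^3$ and $|D(V^-)|=2^8$, we have $|D(V^+)|=2^3\cdot2^{14}/2^8=2^9$.

The projection of $\gamma_0$ to $(V^+)^\vee$ is $\frac12(\gamma_0+\epsilon\gamma_0)-\frac14(H_1^2+H_2^2)$. Twice this class is not integral, because $A$ is primitive. Hence $|D(V^+)[2]|\le2^8$. The projection of $\sigma_0$ is $\sigma_0-\frac12H_1H_2$. It gives an element of $D(V^+)[2]$ with square $\sigma_0^2-\frac12\notin\ZZ$. So the right side of~\eqref{eq:glue} is a proper subgroup of $D(V^+)[2]$, and has order at most $2^7$. This proves the claim.

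By~\eqref{eq:glue}, an isometry $V^+(X)\to V^+(X')$ matches the two gluing groups. It therefore induces an isometry of the quadratic space $E_7/2E_7$. The Weyl group of $E_7$ surjects onto $\operatorname{O}(E_7/2E_7)\cong\operatorname{Sp}_6(\FF_2)$, so we can choose a compatible isometry $V^-(X)\to V^-(X')$. The two isometries glue. The result respects Hodge structures because $V^-$ has type $(2,2)$.
\end{proof}

\subsection{Recovering the fourfold}
Let $C$ be a smooth plane sextic and let $(S,h)$ be the associated K3 surface of degree two. Let $P$ be the lattice $h^\perp\subset H^2(S,\ZZ)$, with the sign of its form reversed and its Hodge structure twisted to weight four. We need three known facts.
\begin{enumerate}
\item[(a)] A Verra fourfold whose fibration $p_1$ has discriminant $C$ is determined up to isomorphism by a nonzero point $\eta\in\Pic(C)[2]$. For general $C$, every nonzero $\eta$ occurs. See~\cite[Section~4]{Bea2} and~\cite[Section~9]{vG}.
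\item[(b)] Its lattice $V$ is a Hodge sublattice of index two in $P$. The embedding is canonical up to sign and is locally constant in families. See~\cite[Proposition~II.2.1]{Las} and~\cite[Section~9]{vG}.
\item[(c)] Exactly $2^{20}-1$ sublattices of index two in $P$ have discriminant group $(\ZZ/2)^3$~\cite[Section~9]{vG}. The monodromy of smooth sextics acts on them as $\operatorname{Sp}_{20}(\FF_2)$ acts on nonzero vectors, hence transitively~\cite{Bea3}.
\end{enumerate}
For general $C$, the map $\eta\mapsto V$ is monodromy equivariant. By (c) it is surjective, and hence bijective. By deformation it is injective, where defined, for every smooth $C$. So $(S,h)$ and the sublattice $V\subset P$ determine the fourfold.

\begin{proposition}[Torelli]\label{prop:torelli}
Let $X$ and $X'$ be $\ZZ/2$-Hodge-general symmetric Verra fourfolds. If $T(X)$ and $T(X')$ are Hodge isometric, then $(X,\epsilon)\cong(X',\epsilon')$.
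\end{proposition}

\begin{proof}
We first check that the discriminant sextics are smooth. At a singular point $x$ of the discriminant of $p_1$, the form $f(x,-)$ has rank at most one~\cite[Proposition~1.2]{Bea1}. The fibre over $x$ then contains a plane $\Pi$ of degree $(0,0,1)$. The invariant Hodge class $\Pi+\epsilon\Pi$ lies in $A_\QQ$, so it equals $\frac12(H_1^2+H_2^2)$. This contradicts the primitivity of $A$.

Lemma~\ref{lem:extend} gives a Hodge isometry $\phi\colon V(X)\to V(X')$. In $D(V)\cong D(A)$, the nonzero elements of integral square are $e_1=\frac12H_1^2$, $e_2=\frac12H_2^2$ and $e_1+e_2$. The involution exchanges $e_1$ and $e_2$, and their product is $\frac12$. So the quadratic form of $D(V)$ takes the value $1\bmod 2$ on $e_1+e_2$. The even overlattices of index two of $V$ thus correspond to $e_1$ and $e_2$, and $\epsilon$ exchanges them.

After composing $\phi$ with $\epsilon$ if necessary, it extends to a Hodge isometry $P\to P'$. Since $D(P)=\ZZ/2$, it extends further to $H^2(S,\ZZ)\to H^2(S',\ZZ)$, sending $h$ to $h'$. By the Torelli theorem for K3 surfaces, it comes from an isomorphism $(S,h)\cong(S',h')$. This isomorphism matches $V(X)$ with $V(X')$. Hence $X\cong X'$.

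Identify $X$ with $X'$. Both involutions exchange $H_1$ and $H_2$. Both act as $1$ on $T(X)$ and as $-1$ on its orthogonal complement in $V$. So $g=\epsilon\epsilon'$ preserves each fibration and acts trivially on $V$. By (b), the automorphism that $g$ induces on $S$ acts on $P$ as $\pm1$. It is therefore the identity or the covering involution, and $g$ acts trivially on the base of $p_1$. The same holds for $p_2$. Thus $g$ is the identity or the map $w\mapsto-w$. The latter acts as $-1$ on $V$, so $g=1$.
\end{proof}

\section{The equivariant birational invariant}
\label{sec:obstruction}

We return to the notation of Section~\ref{sec:invariants}. Let $\pi\colon\widetilde Y\to Y$ be the blowup of a smooth $G$-invariant centre $Z$ of codimension $c\ge2$, whose components are permuted transitively. Let $\fq$ be the Novikov variable of a line in an exceptional fibre. Let
\[
R=\CC((\fq^{-1/(2c-2)}))[[Q,\widetilde\tau]]
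\]
be the graded completed ring in which $Q$ denotes the Novikov variables of $Y$, and $\widetilde\tau$ denotes the invariant Hodge parameter of $\widetilde Y$. It contains $R_{\widetilde Y}$ and receives the Novikov variables of $Z$.

The following is~\cite[Theorem~5.18]{Iri}, at $z=0$ and restricted to invariant Hodge parameters. Its compatibility with Hodge classes is shown in~\cite{KKPY,Gue1,Gue2}, and its equivariance is~\cite[Theorem~5.2]{Fay}.

\begin{theorem}[Equivariant Iritani decomposition]\label{thm:iritani}
There are classes $\tau\in\HH^G(Y)\otimes R$ and $\varsigma_1,\dots,\varsigma_{c-1}\in\HH^G(Z)\otimes R$, and a $G$-equivariant $R$-linear isomorphism
\[
\Psi\colon H^*(\widetilde Y)\otimes R\longrightarrow\bigl(H^*(Y)\oplus H^*(Z)^{\oplus(c-1)}\bigr)\otimes R,
\]
with the following properties.
\begin{enumerate}
\item[(i)] $\Psi$ carries $\kappa^{\widetilde Y}_{\widetilde\tau}$ to $\kappa^Y_\tau\oplus\bigoplus_j\kappa^Z_{\varsigma_j}$. It preserves parity, the span of the Hodge classes, and the orthogonal complement of that span.
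\item[(ii)] The map $\widetilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{c-1})$ is a formally invertible change of variables.
\item[(iii)] At $Q=\widetilde\tau=0$, the class $\tau$ lies in $\fq^{-1}H^{>0}(Y)[\fq^{-1}]$, and the $H^0$-component of each $\varsigma_j$ is nonzero. At the same point, the $H^*(Y)$-component of $\Psi(\pi^*\alpha)$ is $\alpha+O(\fq^{-1})$.
\end{enumerate}
\end{theorem}

By (ii), we may use the displacements of $\tau$ and the $\varsigma_j$ from their values at $Q=\widetilde\tau=0$ as coordinates on $R$. This has two consequences. First, the substitution $R_Y\to R$ is injective, since by (iii) it is undone by setting $\fq^{-1}=0$. Second, no eigenvalue of $\kappa^Y_\tau$ is an eigenvalue of a $\kappa^Z_{\varsigma_j}$. Indeed, the $H^0$-coordinate of $\varsigma_j$ translates all eigenvalues of the latter and does not occur in the former. Therefore
\begin{equation}\label{eq:rho}
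\rho^G_{\widetilde Y}(\lambda)=\rho^G_Y(\lambda)\qquad\text{for every eigenvalue $\lambda$ of $\kappa^Y_\tau$.}
\end{equation}

The next lemma is~\cite[Proposition~5.5]{Fay} in the form that we need.

\begin{lemma}[Surface centres]\label{lem:surface}
Let $Z$ be a $G$-surface with $T(Z)\ne0$. Then $\kappa^Z_\tau$ acts on $T(Z)$ as the scalar $t^0$, and $(\lambda-t^0)^3$ divides its characteristic polynomial on $\HH^G(Z)$.
\end{lemma}

\begin{proof}
A class $\gamma\in T(Z)$ has degree zero on every curve. The divisor equation gives $\Eu_\tau\star_\tau\gamma=\Eu_\tau\cup\gamma=t^0\gamma$.

Since $p_g(Z)>0$, the minimal model of $Z$ is unique, and $Z$ is obtained from it by blowing up $G$-orbits of points. By Theorem~\ref{thm:iritani}(i) and~\eqref{eq:rho}, we may assume that the canonical class is nef. The dimension axiom then shows that $\kappa^Z_\tau-t^0$ strictly raises cohomological degree, so it is nilpotent. Finally, $\HH^G(Z)$ contains $1$, an invariant ample class and the square of that class.
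\end{proof}

\begin{proposition}[Birational invariance]\label{prop:invariant}
Let $Y$ be a smooth projective $G$-fourfold with $h^{2,0}=0$. For a blowup $\pi$ as above, $T_G(\widetilde Y)=\pi^*T_G(Y)$.

Consequently, suppose that $T_G(Y)=T(Y)$, and let $Y'$ be a smooth projective fourfold that is $G$-birational to $Y$. Then $T(Y)$ is Hodge isometric to a primitive Hodge sublattice of $T(Y')$.
\end{proposition}

\begin{proof}
Put $T(Z)=0$ if $Z$ is not a surface. If it is a surface, then $c=2$. In either case $\Psi$ identifies $T(\widetilde Y)\otimes R$ with $(T(Y)\oplus T(Z))\otimes R$.

The divisibility in Lemma~\ref{lem:surface} survives the substitution of $\varsigma_1$. So the eigenvalue on $T(Z)$ has $\rho^G_{\widetilde Y}\ge3$. Together with~\eqref{eq:rho} and Lemma~\ref{lem:constant}, this gives
\begin{equation}\label{eq:M}
\Psi\bigl(M(\widetilde Y)\otimes R\bigr)=\bigl(M(Y)\oplus0\bigr)\otimes R .
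\end{equation}

Now set $Q=\widetilde\tau=0$. By (iii), the operator $\kappa^Y_\tau$ becomes cup product with classes of positive degree, so it vanishes on $T(Y)$. On $T(Z)$, the operator $\kappa^Z_{\varsigma_1}$ is a nonzero scalar. Hence the kernel of $\kappa^{\widetilde Y}$ on $T(\widetilde Y)$ has the same dimension as $T(Y)$. By~\eqref{eq:M}, this kernel contains $M(\widetilde Y)$.

The kernel also contains $\pi^*T(Y)$. Indeed, the classical product with $c_1(\widetilde Y)$ vanishes on $T(\widetilde Y)$. The quantum terms involve only curves contracted by $\pi$, and they vanish because $T(Y)$ restricts to zero in $H^4(Z,\QQ)$. Comparing dimensions gives $M(\widetilde Y)\subset\pi^*T(Y)_\CC$.

Let $\pi^*\alpha\in M(\widetilde Y)$. By (iii) and~\eqref{eq:M}, a series $\alpha+O(\fq^{-1})$ has all its coefficients in $M(Y)$. So $\alpha\in M(Y)$. The spaces $M(\widetilde Y)$ and $M(Y)$ have equal dimension by~\eqref{eq:M}. Therefore $M(\widetilde Y)=\pi^*M(Y)$. Since $\pi^*T(Y)$ is a direct summand of $T(\widetilde Y)$, we conclude that $T_G(\widetilde Y)=\pi^*T_G(Y)$.

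By equivariant weak factorization~\cite{AKMW}, $Y$ and $Y'$ are joined by such blowups and blowdowns. Each $\pi^*$ respects cup products and Hodge structures. So $T_G(Y')$ is a Hodge sublattice of $T(Y')$ that is Hodge isometric to $T_G(Y)=T(Y)$.
\end{proof}

\begin{lemma}\label{lem:verra}
If $X$ is a $\ZZ/2$-Hodge-general symmetric Verra fourfold and $G=\langle\epsilon\rangle$, then $T_G(X)=T(X)$.
\end{lemma}

\begin{proof}
There is a single Novikov variable $q$, and $\HH^G(X)$ is the invariant ambient cohomology. At $\tau=0$, the characteristic polynomial of $\kappa^X_\tau$ on this space is
\[
\lambda^2(\lambda^2-128q)(\lambda^2+16q),
\]
and $\kappa^X_0$ vanishes on $T(X)$; see~\cite[Propositions~6.2 and~6.3]{Fay} and~\cite{BGMP}. Extend the specialization $\tau=0$ to the integral closure of $R_X$ in $K_X$. Every eigenvalue $\lambda$ on $T(X)$ specializes to $0$. Multiplicities cannot drop under specialization, so $\rho^G_X(\lambda)\le2$.
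\end{proof}

\begin{theorem}[Equivariant birational Torelli]\label{thm:main}
Let $X$ and $X'$ be smooth symmetric Verra fourfolds, and assume that $X$ is $\ZZ/2$-Hodge-general. Their involutions are conjugate in $\Cr_4$ if and only if $(X,\epsilon)\cong(X',\epsilon')$.
\end{theorem}

\begin{proof}
Both fourfolds are rational by Theorem~\ref{thm:rational}. Their involutions are conjugate in $\Cr_4$ exactly when the two pairs are $\ZZ/2$-birational. This certainly holds if the pairs are isomorphic.

Conversely, assume that the pairs are $\ZZ/2$-birational. By Lemma~\ref{lem:verra} and Proposition~\ref{prop:invariant}, the rank $14$ lattice $T(X)$ is Hodge isometric to a primitive sublattice of $T(X')$. But $T(X')$ is primitive in $V^+(X')$, which also has rank $14$. So these three lattices coincide. Thus $X'$ is $\ZZ/2$-Hodge-general, and $T(X)$ is Hodge isometric to $T(X')$. Proposition~\ref{prop:torelli} gives $(X,\epsilon)\cong(X',\epsilon')$.
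\end{proof}

\appendix

\section{Smoothness of the linearizable members}

\begin{proposition}\label{prop:smooth}
A general member of the linear system~\eqref{eq:system} is smooth.
\end{proposition}

\begin{proof}
Apply $(x_1,x_2)\mapsto(x_1+x_2,x_1-x_2)/\sqrt2$ on both factors, together with $w\mapsto x_0y_0-w$. Up to scalars, this exchanges the primed and unprimed forms, including $R$ and $R'$. So it preserves $\mathcal L$ and exchanges $\Sigma$ with $\Sigma'$.

We first determine the base locus. Take a base point.
\begin{itemize}
\item If $(w',m')\ne(0,0)$, then $w=m=p=0$. The equation $R=0$ gives $n=0$, so the point lies on $\Sigma$.
\item If $(w,m)\neq(0,0)$, the point lies on $\Sigma'$ by symmetry.
\item Otherwise $w=w'=m=m'=0$, so $x_0y_0=0$. Say $x_0=0$. Then $x_2y_0=(x_1-x_2)y_0=0$, so $y_0=0$ and the point lies on $\Sigma_0$.
\end{itemize}
By Bertini's theorem, a general member is smooth away from $\Sigma_0\cup\Sigma\cup\Sigma'$.

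At a base point, let $D$ be the span of the differentials of the forms~\eqref{eq:system}. Being singular there imposes $\dim D$ linear conditions on $\mathcal L$. By a dimension count, it suffices to show that $\dim D\ge1$ everywhere, that $\dim D\ge2$ off a finite set, and that $\dim D\ge3$ off a curve.

Along $\Sigma$, the conormal space is spanned by $dw,dm,dn,dp$, subject to the single relation
\[
x_1\,dm-x_2\,dn-x_0\,dp=0 .
\]
Where $x_0\ne0$ we have $w'\ne0$, so $D$ contains $dw$, $dm$ and $dp$. These span a space of dimension three if $x_2\ne0$, and of dimension two otherwise. On the curve $x_0=0$ we have $p'=x_1^2+x_2^2$ and $r=x_1^2-x_2^2$. These never vanish together, so either $wp'$ or $R$ shows that $dw\in D$. Away from the finitely many points of this curve where $x_2p'=0$, the form $mp'$ contributes the independent differential $dm$. The same conclusions hold along $\Sigma'$.

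On $\Sigma_0\setminus(\Sigma\cup\Sigma')$, both $p$ and $p'$ are nonzero. So $D$ contains $dw$, together with
\[
dm=x_2\,dy_0+y_2\,dx_0\qquad\text{and}\qquad dm+dm'=x_1\,dy_0+y_1\,dx_0 .
\]
These span a space of dimension three off the curve $x_1y_2=x_2y_1$, and of dimension two on it.
\end{proof}

\end{document}
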